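\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}[1]{\textsl{#1}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\OGW}{OGW}
\renewcommand{\labelenumi}{(\alph{enumi})}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

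\begin{document}

\title[Signed degrees and rational tropical curves]{Signed degrees of tropical
morphisms and rational curves in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gathmann, Kerber and Markwig showed that a morphism of tropical fans of equal
dimension with irreducible target has a degree. They deduced that the number
of rational tropical curves through general points of $\RR^r$ does not depend
on the points. We refine this invariance in every dimension. If the directions
of the ends agree modulo 2 with rays of the fan of $\PP^r$, we give each curve
of odd multiplicity an explicit sign and prove that the signed count is
invariant as well. The congruence condition is optimal for local invariance.
As an application we show that the signed count computes the open
Gromov-Witten invariants of $(\CC\PP^r,\RR\PP^r)$ with boundary point
conditions for all odd $r$.
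\end{abstract}

\maketitle

\section{Introduction}

Many independence statements of tropical enumerative geometry follow from one
theorem of Gathmann, Kerber and Markwig: for a morphism of tropical fans of
the same dimension with irreducible target, all general fibers have the same
total multiplicity (\cite{GKM} corollary 2.26). Applied to the evaluation map,
it shows that the number $N_\Delta$ of rational tropical curves of degree
$\Delta$ in $\RR^r$ through general points is an invariant (\cite{GKM} theorem
5.1).

For plane curves more is true. One can discard the curves of even multiplicity
and count the others with a sign \cite{M}. The result is again independent of
the points \cite{IKS}, and for curves of degree $d$ it is Welschinger's count
of real curves \cite{W1}. There are further refinements in the plane
\cite{GMS,IM}. All of them rest on the fact that the multiplicity of a plane
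curve is a product of areas attached to its vertices, and this formula is not
available for $r\ge3$.

The aim of this paper is to prove the signed independence statement in all
dimensions, and to find its exact range. Our sign is easy to describe. The
multiplicity of a curve is the absolute value of a determinant $D$ formed from
the directions of its edges. We replace each direction by a distinguished
vector in its class modulo 2, obtain a second determinant $\bar D$, and take
the sign of $D\bar D$ whenever $D$ is odd.

In chapter \ref{sec-fans} we put the degree theorem of \cite{GKM} into a form
that allows signs. Chapter \ref{sec-sign} contains our main result, theorem
\ref{thm-main}. Let $e_1,\dots,e_r$ be a basis of $\ZZ^r$ and
$e_0=-e_1-\cdots-e_r$. If each vector of $\Delta$ is congruent modulo 2 to one
of $e_0,\dots,e_r$, then the signed count $W_\Delta$ is preserved at every
wall of the moduli space. Hence $N_\Delta$ is the sum of two counts with
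non-negative integer multiplicities, each of which is invariant by itself. This
covers all curve classes on $\PP^r$, on $(\PP^1)^r$, and on blow-ups of $\PP^r$
in torus fixed points, with arbitrary odd contact orders. In chapter
\ref{sec-sharp} we prove the converse: for every spanning set of non-zero
residues modulo 2 that is not of this kind, there is a degree for which no
choice of signs is preserved at all walls. In chapter \ref{sec-floor} we
compute $W_\Delta$ for curves of degree $d$, and find that it is non-zero
exactly when $r-1$ divides $d-1$. In chapter \ref{sec-app} we identify these
numbers for odd $r$ with the invariants that Solomon and Tukachinsky define by
means of bounding chains \cite{ST1,ST2}, and we deduce lower bounds for real
curves.

The closest earlier work in higher dimension that we know of is the note
\cite{BM1} of Brugall\'e and Mikhalkin. It announces a floor diagram formula
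for the Welschinger invariants of $\PP^2$ and $\PP^3$, obtained from points in
a special position. Chapter \ref{sec-floor} uses their method and arrives at
their recursion, now for all $r$. Arg\"uz and Bousseau \cite{AB} count real
lifts of tropical curves in any dimension, but treat signs and invariance in
dimension two. Blomme \cite{B} constructs refined invariants in $\RR^r$ for a
different problem, with conditions on the ends that are adapted to a 2-form.
The idea behind our sign comes from Mandel and Ruddat \cite{MR}, who write
multiplicities as iterated brackets of polyvector fields. Modulo 2, the
brackets that occur for our degrees are those of the Poisson superalgebra in
$r+1$ odd variables (cf.\ \cite{CK}), and $\bar D$ lifts this observation to
the integers. The proofs in chapters \ref{sec-sign} and \ref{sec-sharp} use
only linear algebra, however.

\section{Balanced multiplicities on tropical fans} \label{sec-fans}

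In this chapter $f:X\to Y$ is a morphism of tropical fans of the same
dimension $k$, in $V=\Lambda\otimes\RR$ and $V'=\Lambda'\otimes\RR$. We use the
notation of \cite{GKM} chapter 2. In particular, $X^{(i)}$ is the set of
$i$-dimensional cones, $\omega_X$ is the weight function, and
$u_{\sigma/\tau}$ is a primitive normal vector.

\begin{definition}[Balanced multiplicities] \label{def-bal}
A \df{multiplicity} for $f$ is a function $\mu:X^{(k)}\to\ZZ$ that vanishes on
all cones on which $f$ is not injective. It is \df{balanced} if
\[ \sum_{\sigma>\tau}\mu(\sigma)\,u_{f(\sigma)/f(\tau)}=0
   \quad\in V'/V'_{f(\tau)} \]
for every $\tau\in X^{(k-1)}$ on which $f$ is injective. The sum is over those
$\sigma$ on which $f$ is injective.
\end{definition}

\begin{example} \label{ex-bal}
\begin{enumerate}
\item Set $m(\sigma):=\omega_X(\sigma)\cdot|\Lambda'_{f(\sigma)}/
f(\Lambda_\sigma)|$ if $f$ is injective on $\sigma$, and $m(\sigma):=0$
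otherwise. The proof of \cite{GKM} proposition 2.25 shows that $m$ is
balanced.
\item If $Y=\RR^k$ then $f(\tau)$ spans a hyperplane. The condition says that
the cones around $\tau$ contribute equally on both sides of it. So in this
case ``balanced'' means ``locally invariant''.
\end{enumerate}
\end{example}

The argument of \cite{GKM} applies to any balanced multiplicity; their
corollary 2.26 is the case $\mu=m$ of the following statement.

\begin{proposition} \label{prop-degree}
Let $Y$ be irreducible and $\mu$ balanced. For general $Q\in|Y|$ the number
\[ \deg_\mu f:=\sum_{P:\,f(P)=Q}\frac{\mu(\sigma_P)}{\omega_Y(\sigma'_Q)} \]
does not depend on $Q$. Here $\sigma_P$ and $\sigma'_Q$ are the maximal cones
containing $P$ and $Q$.
\end{proposition}

\begin{proof}
A balanced multiplicity stays balanced under refinement, since a new
$(k-1)$-cone inside an old maximal cone has two neighbors with equal
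multiplicity and opposite normal vectors. Subdivide $Y$ by hyperplanes that cut
out its cones and the images of the cones of $X$, and subdivide $X$ by their
preimages. Then $f$ maps cones onto cones.

Set $\nu(\sigma'):=\sum_{f(\sigma)=\sigma'}\mu(\sigma)$ for $\sigma'\in
Y^{(k)}$, and let $\tau'\in Y^{(k-1)}$. Each $\sigma$ with $f(\sigma)>\tau'$
has exactly one face $\tau$ with $f(\tau)=\tau'$. Adding the equations of
definition \ref{def-bal} for these $\tau$ gives the balancing condition for
$\nu$ at $\tau'$. For a large integer $M$ the weights $\nu+M\omega_Y$ therefore
define a tropical fan with support $|Y|$. By \cite{GKM} lemma 2.21 they are
proportional to $\omega_Y$, and hence so is $\nu$.
\end{proof}

\begin{definition}[Sign rules]
A \df{sign rule} for $f$ is a balanced multiplicity $\eps$ such that
$\eps(\sigma)=\pm1$ if $m(\sigma)$ is odd and $\eps(\sigma)=0$ if $m(\sigma)$
is even.
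\end{definition}

\begin{corollary} \label{cor-split}
Let $Y$ be irreducible and let $\eps$ be a sign rule for $f$. Then
$m^\pm:=(m\pm\eps)/2$ are non-negative multiplicities with sum $m$, and both
$\deg_{m^+}f$ and $\deg_{m^-}f$ are independent of the general point.
\end{corollary}

\begin{proof}
The balancing condition is linear, so proposition \ref{prop-degree} applies.
\end{proof}

\section{Signs of tropical curves in $\RR^r$} \label{sec-sign}

Let $r\ge2$ and $\Lambda=\ZZ^r$. We consider labeled rational tropical curves
in $\RR^r$ with set of ends $[N]=\{1,\dots,N\}$. The first $n\ge1$ ends are
contracted, and we call them \df{marks}. The directions of the other ends form
the degree $\Delta$. We always assume that
\begin{equation} \label{eq-dim}
N-3=r(n-1).
\end{equation}
By \cite{GKM} propositions 4.7 and 4.8, evaluation at the marks is then a
morphism
\[ \ev:\calM_{0,N,\mathrm{trop}}\times\RR^r\to\RR^{rn} \]
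of tropical fans of the same dimension. The maximal cones of the source
correspond to trivalent trees with ends $[N]$, which we call \df{types}. The
cones of codimension one correspond to trees with one 4-valent vertex, which we
call \df{walls}.

\begin{construction}[The evaluation matrix]
For $B\subset[N]$ let $v(B)$ be the sum of the directions of the ends in $B$,
and let $n_B$ be the number of marks in $B$. For $u\in\Lambda$ let
$u^B\in\Lambda^n$ have the entry $u$ at the marks in $B$ and $0$ at the other
marks. Let $K$ be the quotient of $\Lambda^n$ by the diagonal, and fix an
orientation of $K$. We set
\[ a(B):=v(B)^B. \]
A \df{branch} of a tree is a single end, or the set of ends on one side of a
bounded edge. If $B$ is a single end then $a(B)=0$. The two sides $B$ of a
bounded edge give the same class $a(B)\in K$, which we call the \df{column} of
the edge. It is the derivative of $\ev$, modulo translations, with respect to
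the length of the edge.

By \eqref{eq-dim} the columns of a type $T$ form a square matrix. After
ordering the bounded edges we denote its determinant by $D(T)$. By \cite{GKM}
remark 5.2, the multiplicity $m$ of a curve $C$ of type $T$ is $\mult
C=|D(T)|$. We call $T$ and $C$ \df{odd} if this number is odd.
\end{construction}

\begin{lemma} \label{lem-wall}
Let $B_1,\dots,B_4$ be the branches at the 4-valent vertex of a wall. For
$s=2,3,4$ let $T_s$ be the adjacent type with the new branch $B_1\cup B_s$.
Order the edges of these three types in the same way, with the new edge always
in the same position. Then
\[ D(T_2)+D(T_3)+D(T_4)=0. \]
A multiplicity $\mu$ for $\ev$ is balanced if and only if
$\sum_s\mu(T_s)\sgn D(T_s)=0$ at every wall.
\end{lemma}

\begin{proof}
Comparing entries gives
\[ \sum_{s=2}^4a(B_1\cup B_s)=v(B_1)^{[N]}+\sum_{s=1}^4a(B_s). \]
In $K$ the right hand side is a sum of columns of the wall, which proves the
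first claim. If $\ev$ is injective on the wall, then $\sgn D(T_s)$ tells us on
which side of its image the image of $T_s$ lies. Otherwise all $D(T_s)$ vanish.
The second claim now follows from example \ref{ex-bal} (b).
\end{proof}

\begin{definition}[Frames and labels]
A \df{frame} is a tuple $e_0,\dots,e_r\in\Lambda$ with sum zero such that
$e_1,\dots,e_r$ is a basis. A degree is \df{colored} by the frame if each of
its vectors is congruent modulo 2 to some $e_i$. We call $i$ the \df{color} of
the corresponding end. The \df{label} of $B\subset[N]$ is
\[ I(B):=\{i\in\{0,\dots,r\};\;
   n_B+\#\{\text{ends of color $i$ in $B$}\}\text{ is odd}\}. \]
We set
\[ \bar v(B):=\sum_{i\notin I(B)}e_i,\qquad \bar a(B):=\bar v(B)^B. \]
\end{definition}

Thus an end of color $i$ has label $\{i\}$, a mark has label $\{0,\dots,r\}$,
and the label of a disjoint union is the symmetric difference of the labels.
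We have $\bar v(B)\equiv v(B)$ and $\bar a(B)\equiv a(B)$ modulo 2, and $\bar
a(B)=0$ for a single end. For the rest of this chapter we assume that $\Delta$
is colored. For a branch $B$ we let $L_B\subset\Lambda^n$ be the subgroup
generated by the $\bar a(B')$ for all branches $B'\subset B$, including $B$.

\begin{lemma} \label{lem-label}
Let $T$ be an odd type.
\begin{enumerate}
\item Every branch $B$ satisfies $|I(B)|=rn_B-|B|+2$.
\item For every branch $B$ and $i\notin I(B)$ we have $e_i^B\in L_B$.
\item The two sides of a bounded edge have complementary labels, and more
generally $I([N])=\{0,\dots,r\}$.
\item At every vertex exactly one color, the \df{color of the vertex}, lies in
the labels of all three branches. Every other color lies in exactly one of
them.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B_1,B_2$ be two branches at a common vertex, with labels $I_1,I_2$. We
first show that
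\begin{equation} \label{eq-meet}
\text{if $B_1$ and $B_2$ satisfy (a) and (b), then $|I_1\cap I_2|\le1$.}
\end{equation}
We may assume $I_1\cup I_2\ne\emptyset$. Let $Q_s$ be the quotient of
$(\Lambda/2\Lambda)^{\{\text{marks in }B_s\}}$ by the image of $L_{B_s}$. The
group $L_{B_s}$ is generated by $|B_s|-1$ elements, so $\dim Q_s\ge|I_s|-1$ by
(a). As $T$ is odd, its columns and the diagonal span $(\Lambda/2\Lambda)^n$.
A bounded edge either cuts off a branch contained in $B_1$ or $B_2$, or has
all of $B_1\cup B_2$ on one side. Hence the diagonal map
$\Lambda/2\Lambda\to Q_1\oplus Q_2$ is surjective. By (b) it kills all $e_i$
with $i\notin I_1\cup I_2$. So $|I_1\cup I_2|-1\ge|I_1|+|I_2|-2$, which is
\eqref{eq-meet}.

We prove (a) and (b) by induction on $|B|$. They are clear for single ends.
Otherwise $B$ splits at its first vertex as $B_1\cup B_2$, and by induction
\[ e_i^B\in L_{B_1}+L_{B_2}\qquad\text{for } i\notin I_1\cup I_2. \]
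If $I_1\cap I_2$ were empty we would get $\bar a(B)\in L_{B_1}+L_{B_2}$, and
the columns of $T$ would be dependent modulo 2. So $I_1\cap I_2=\{k\}$ for some
$k$ by \eqref{eq-meet}. Then $|I(B)|=|I_1|+|I_2|-2$, which gives (a). Moreover
$\bar a(B)=e_k^B+\sum_{i\notin I_1\cup I_2}e_i^B$, which gives (b).

Since $v([N])=0$, the label $I([N])$ is either empty or all of
$\{0,\dots,r\}$. At the vertex of a mark, the other two labels have at most
one element each by \eqref{eq-meet}. Hence $|I([N])|\ge r-1>0$, proving (c).
It follows that each color lies in one or three of the labels at a vertex. By
(a) and \eqref{eq-dim} the sizes of these labels add up to $rn-N+6=r+3$. This
proves (d).
\end{proof}

\begin{definition}[The sign of a curve] \label{def-sign}
Let $T$ be an odd type. By lemma \ref{lem-label} (c) the two sides $B$ of a
bounded edge have opposite vectors $\bar v(B)$, and so give the same class
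$\bar a(B)\in K$. We call it the \df{reduced column} of the edge. Let $\bar
D(T)$ be the determinant of the reduced columns, ordered as for $D(T)$. It is
congruent to $D(T)$ modulo 2, hence non-zero. We set
\[ \eps(T):=\sgn\big(D(T)\,\bar D(T)\big). \]
For all other types we set $\eps(T):=0$.
\end{definition}

The sign does not depend on the order of the edges, the orientation of $K$, or
the numbering of the ends, since these choices affect $D$ and $\bar D$ in the
same way.

\begin{theorem} \label{thm-main}
Let $r\ge2$, and let $\Delta$ be a colored degree satisfying \eqref{eq-dim}.
Then $\eps$ is a sign rule for $\ev$. In particular, each of the sums
\[ \sum_C\eps(C),\qquad \sum_C\frac{\mult C+\eps(C)}2,\qquad
   \sum_C\frac{\mult C-\eps(C)}2 \]
over the rational tropical curves of degree $\Delta$ through $n$ general
points of $\RR^r$ is independent of the points.
\end{theorem}

\begin{proof}
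By proposition \ref{prop-degree} and corollary \ref{cor-split} it suffices to
check the condition of lemma \ref{lem-wall} at a wall. The three determinants
add up to zero, so either none or exactly two of the adjacent types are odd.
In the first case there is nothing to show. In the second we number the
branches so that the odd types are $T_3$ and $T_4$. As $\eps\cdot\sgn D=\sgn\bar
D$ for odd types, it is enough to prove that
\begin{equation} \label{eq-bar}
\bar D(T_3)+\bar D(T_4)=0.
\end{equation}

Write $I_s=I(B_s)$. By lemma \ref{lem-label} each color lies in one or three of
these four labels, and their sizes add up to $rn-N+8=r+5$. So exactly two
colors $j,k$ lie in three labels. At least two of the labels contain both $j$
and $k$. By lemma \ref{lem-label} (d), applied to $T_3$ and $T_4$, any two such
labels must be $I_1,I_2$ or $I_3,I_4$. By symmetry we may therefore assume
\[ j,k\in I_3\cap I_4,\qquad j\notin I_1,\qquad k\notin I_2. \]

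We now compute in $K$ modulo the reduced columns of the wall, and write $e_i^s$
for the class of $e_i^{B_s}$. We have the relations
\[ \sum_se_i^s=0,\qquad\sum_ie_i^s=0,\qquad e_i^s=0\ \text{ for }i\notin I_s, \]
the last one by lemma \ref{lem-label} (b). A color $i\ne j,k$ lies in only one
label, so $e_i^s=0$ for all $s$. Hence $e_k^s=-e_j^s$ for all $s$. It follows
that $e_k^1=-e_j^1=0$ and $e_k^2=0$, and thus $e_k^3+e_k^4=0$.

For $s=3,4$ the label of $B_1\cup B_s$ contains $j$ but not $k$. So the class
of $\bar a(B_1\cup B_s)$ is $e_k^1+e_k^s=e_k^s$. Hence the sum of the two new
reduced columns lies in the span of the reduced columns of the wall. This
proves \eqref{eq-bar}.
\end{proof}

\begin{remark} \label{rem-unlab}
Let $N>3$ and $D(T)\ne0$. Then no vertex carries two non-contracted ends, as
its third edge would have column zero. So $T$ has no non-trivial automorphism
fixing the marks, and the group that relabels ends of equal direction acts
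freely on such curves. We write $W_\Delta$ for the sum of $\eps(C)$ over
\textsl{unlabeled} curves. It is the first sum of theorem \ref{thm-main}
divided by the order of this group.
\end{remark}

\section{Degrees without a sign rule} \label{sec-sharp}

It is natural to ask whether theorem \ref{thm-main} holds for all degrees,
possibly with other signs. Let $n\ge2$. If the residues of $\Delta$ do not span
$\Lambda/2\Lambda$, there are no odd curves. The same is true if some end has
residue zero: its vertex then gives a column that vanishes modulo 2, or two
congruent columns. For $r=2$ every remaining degree is colored. In general the
remaining sets of residues are settled by the following theorem.

\begin{theorem} \label{thm-sharp}
Let $S$ be a set of non-zero vectors spanning $\Lambda/2\Lambda$. Then $\ev$
has a sign rule for every degree with residues in $S$ satisfying
\eqref{eq-dim} if and only if $S$ is contained in the reduction of a frame.
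\end{theorem}

\begin{proof}
One direction is theorem \ref{thm-main}. Assume that $S$ is not contained in
the reduction of a frame. In this proof we write vectors modulo 2. Choose a
basis $e_1,\dots,e_r\in S$ and let $e_0$ be its sum. Bases of $\Lambda/2\Lambda$
lift to bases of $\Lambda$, so $S$ contains a vector $g$ other than
$e_0,\dots,e_r$. After reordering we have $g=e_1+\cdots+e_k$ with $2\le k\le
r-1$. Let $\xi$ and $\eta$ be the second and the last coordinate.

\smallskip
\textsl{Step 1: a family of types.}
A \df{comb} $(b_1,\dots,b_l)$ is the branch obtained from a mark by adding ends
with residues $b_1,\dots,b_l$ one at a time. Its $l$ bounded edges, the last of
which is its \df{stem}, have the residues $b_1+\cdots+b_i$. We use four combs
$X,X',Y,Z$. The entries of each comb $M$ are a basis of the kernel of a linear
form $\alpha_M$:
\[ \begin{array}{c|c|c|c}
M&\text{entries}&\alpha_M&(\xi,\eta)(v(M))\\ \hline
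X,\,X'&e_i\quad(1\le i\le r,\ i\ne2)&\xi&(0,1)\\
Y&g,e_2,\dots,e_{r-1}&\eta&(0,0)\\
Z&e_i\quad(0\le i\le r-1,\ i\ne2)&\xi+\eta&(1,1)
\end{array} \]
For branches $M,M'$ let $[M,M']$ be the branch that joins them at a new vertex,
with a new stem. Let $M_1\cdots M_l$ be a sequence of such bracket expressions
that uses each of the four combs once. We associate to it the following type.
A path starts with an end of residue $e_2$, passes $l$ vertices at which
$M_1,\dots,M_l$ are attached, and stops at a vertex carrying a fifth mark and
an end of residue $g+e_2+\cdots+e_r$. The residues of all ends add up to zero,
and \eqref{eq-dim} holds.

The last end and the end $e_0$ of $Z$ may have residues outside $S$. We replace
them by the combs $(g,e_2,\dots,e_r)$ and $(e_1,\dots,e_r)$. Each replacement
adds one mark and $r$ columns, which are supported at this mark and form a
basis modulo 2. So it preserves \eqref{eq-dim} and the parity of $D$. Finally
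we lift the residues of the ends to integer vectors with sum zero. This gives
one degree $\Delta$ with residues in $S$ for all our types.

\smallskip
\textsl{Step 2: the odd words.}
Let $M_1M_2M_3M_4$ be a sequence without brackets. We compute the parity of $D$
before the two replacements, and identify $K$ with $\Lambda^4$ by making the
entry of the fifth mark zero. Modulo 2, the columns of a comb $M$ span
$\ker\alpha_M$ at its mark. After dividing by these columns, the four bounded
edges of the path give a triangular matrix with diagonal entries
\[ \alpha_{M_i}\big(e_2+v(M_1)+\cdots+v(M_{i-1})\big). \]
By the table, the entries of $X$ and $X'$ are both 1 exactly when these two
letters precede $Z$. In that case the entry of $Z$ is 1 as well. The entry of
$Y$ is 1 exactly when $Y$ is the second or the fourth letter. So the odd words
are
\[ XYX'Z,\qquad X'YXZ,\qquad XX'ZY,\qquad X'XZY. \]

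\smallskip
\textsl{Step 3: the contradiction.}
We order the edges as follows. For one of the four combs let $\calE(M)$ consist
of its stem. Let $\calE([M,M'])$ be the new stem followed by $\calE(M)$ and
$\calE(M')$. All these lists have odd length. For the type $M_1\cdots M_l$ take
$\calE(M_1),E_1,\dots,\calE(M_l),E_l$, where $E_i$ is the edge of the path
after its $i$-th vertex, followed by all other bounded edges in a fixed order.

Assume that $\eps$ is any sign rule for $\Delta$, and set
$\gamma:=\eps\cdot\sgn D\in\{0,\pm1\}$. The types $\cdots MM'\cdots$,
$\cdots M'M\cdots$ and $\cdots[M,M']\cdots$ are adjacent to a common wall. If
$E$ denotes the new edge, their orders differ only in the segments
\[ (\calE(M),E,\calE(M')),\qquad(\calE(M'),E,\calE(M)),\qquad
   (E,\calE(M),\calE(M')). \]
The first is an odd and the second an even permutation of the third. So lemma
\ref{lem-wall} gives
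\[ \gamma(\cdots[M,M']\cdots)=\gamma(\cdots MM'\cdots)-\gamma(\cdots M'M\cdots). \]
We expand brackets and omit the words that are not odd:
\begin{align*}
\gamma([[X,Y],X']\,Z)&=\gamma(XYX'Z)+\gamma(X'YXZ),\\
\gamma(X\,[Y,[X',Z]])&=\gamma(XYX'Z)-\gamma(XX'ZY),\\
\gamma([X,X']\,ZY)&=\gamma(XX'ZY)-\gamma(X'XZY),\\
\gamma(X'\,[Y,[X,Z]])&=\gamma(X'YXZ)-\gamma(X'XZY).
\end{align*}
The right hand sides are even and the left hand sides lie in $\{0,\pm1\}$, so
all four vanish. The last three equations give $\gamma(XYX'Z)=\gamma(X'YXZ)=
\pm1$. This contradicts the first.
\end{proof}

\begin{remark}
Theorem \ref{thm-sharp} concerns local invariance. It does not exclude that
the failures at different walls cancel in the total sum. Nor does it exclude
sign rules for particular degrees that are not colored.
\end{remark}

\section{Curves of degree $d$ and floor diagrams} \label{sec-floor}

Now let $\Delta$ contain each of $e_0,\dots,e_r$ exactly $d$ times, and write
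$W^r_d:=W_\Delta$. Up to negating the frame, these are the curves of degree $d$
of \cite{GKM}. Condition \eqref{eq-dim} reads $(r+1)(d-1)=(r-1)(n-2)$. We will
see that the relevant solutions are
\begin{equation} \label{eq-J}
d=(r-1)J+1,\qquad n=(r+1)J+2\qquad(J\ge0),
\end{equation}
and for these we set $w^r_J:=(-1)^{rJ}\,W^r_d$.

\begin{example} \label{ex-line}
We also need the case $r=1$ of \eqref{eq-J}, in which we give the two ends
$e_0,e_1$ the colors $0,1$. There is one curve through $2J+2$ distinct points
of $\RR$, and it has multiplicity 1. Definition \ref{def-sign} makes sense for
it, since $I([N])=\{0,1\}$. A branch consisting of the end $e_1$ and $k$ marks
has $\bar v=(-1)^{k-1}v$. Multiplying over $k=1,\dots,2J+1$ gives the sign
$(-1)^J$. So we set $w^1_J:=1$.
\end{example}

The next lemma is a version of the key lemma of \cite{BM1}. For $i\ne j$ let
$\ell_{ij}$ be the linear form with value $1$ on $e_i$, $-1$ on $e_j$, and $0$
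on the rest of the frame.

\begin{lemma} \label{lem-box}
Let $C$ be a trivalent curve of degree $d$ with $D\ne0$. Then the maximum of
$\ell_{ij}$ on the vertices of $C$ is attained at the vertex of a mark.
\end{lemma}

\begin{proof}
Assume it is not, and consider a vertex at which $\ell_{ij}$ is maximal. An
outgoing edge on which $\ell_{ij}$ increases is an end of direction $e_i$, and
there is at most one by remark \ref{rem-unlab}. So either $\ell_{ij}$ is
constant on all three edges, or the outgoing directions are $e_i$, $u$ and
$-e_i-u$ with $\ell_{ij}(u)=0$. Displace the maximal vertices by $e_i$ in the
first case and by $e_i+u$ in the second, and fix all other vertices. Along each
bounded edge the two displacements differ by a multiple of its direction. This
gives a non-zero vector in the kernel of $\ev$, contradicting $D\ne0$.
\end{proof}

\begin{definition}[Diagrams] \label{def-diagram}
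A \df{diagram} is a tree on the ordered set $\{1,\dots,n\}$ whose vertices are
divided into \df{floors} and \df{stops}, such that every edge joins a floor to
a stop and the following conditions hold.
\begin{enumerate}
\item Each floor $\Phi$ has valence $rj_\Phi+1$ for an integer $j_\Phi\ge0$.
The \df{charge} of a subtree is the sum of $1-j_\Phi$ over its floors, and the
whole tree has charge 1.
\item Each stop has valence 1 or 2. A stop of valence 1 is larger than its
neighbor. A stop of valence 2 lies between its neighbors, and the smaller
neighbor is on the side of positive charge.
\end{enumerate}
\end{definition}

A diagram with $J+1$ floors has $\sum j_\Phi=J$. It has $J$ stops of valence 2
and $(r-1)J+1$ stops of valence 1, so that $n=(r+1)J+2$.

\begin{proposition} \label{prop-floor}
Let $r\ge2$. Then $W^r_d=0$ unless $d$ is of the form \eqref{eq-J}, and
\[ w^r_J=\sum_{\text{diagrams with $J+1$ floors}}\;\;\prod_\Phi
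   w^{r-1}_{j_\Phi}\;>\;0. \]
\end{proposition}

\begin{proof}
We call $e_r$ the vertical direction, and let $\pi$ be the projection along it.
Its target has the frame $\pi(e_0),\dots,\pi(e_{r-1})$. First fix general
projections $\pi(p_1),\dots,\pi(p_n)$ of the points. By lemma \ref{lem-box} the
projections of all vertices lie in a fixed bounded set. Only finitely many
directions occur, so the total variation of height along the non-vertical
bounded edges is bounded. We choose general increasing heights for
$p_1,\dots,p_n$ with gaps much larger than this bound.

\smallskip
\textsl{Step 1: floors.}
Let $C$ be an odd curve through these points. No bounded edge has direction
zero modulo 2. So a vertical bounded edge has a direction congruent to $e_r$,
and its sides have the labels $\{r\}$ and $\{0,\dots,r-1\}$. A floor of $C$ is
a connected component of the union of the closed edges whose direction is not a
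multiple of $e_r$.

Let $\Phi$ be a floor. By balancing, at most one edge leaves $\Phi$ at each of
its vertices, and $\Phi$ has the same number $\delta$ of ends of each color
$i<r$. Let $k$ be the number of edges leaving $\Phi$. Among them let $\mu$ be
the number of marks, and $b$ the number of those leading to a branch with label
$\{r\}$. We have $\mu\le1$ by the choice of the heights. The floor has
$M=r\delta+k-2$ vertices; let $M_i$ be the number of those of color $i$.

By lemma \ref{lem-label} (d) there are $M+2M_i$ pairs of a vertex of $\Phi$ and
a branch at it whose label contains $i$. Each of the $M-1$ bounded edges of
$\Phi$ accounts for exactly one pair. For $i=r$ this gives $2M_r=\mu+b-1$. A
vertex with a branch labeled $\{r\}$ has color $r$, so $M_r\ge b$. Hence
$\mu=1$ and $b=M_r=0$. For $i<r$ the same count now gives $2M_i=\delta+k-1$,
and so $M=rM_0$. With $j:=M_0-\delta$ we obtain
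\[ k=rj+2,\qquad\delta=(r-2)j+1, \]
and $j\ge0$ because $k\ge1$. If we regard the edges leaving $\Phi$ as marks,
$\pi(\Phi)$ is thus a curve in $\RR^{r-1}$ satisfying \eqref{eq-J}.

\smallskip
\textsl{Step 2: the diagram.}
Three odd multiples of $e_r$ cannot add up to zero. So every vertex outside the
floors carries a mark and two vertical edges; we call it a stop. Both vertical
branches at a stop have label $\{r\}$ by lemma \ref{lem-label} (d), whereas all
vertical branches at a floor have label $\{0,\dots,r-1\}$. Hence every vertical
bounded edge joins a floor to a stop, and every vertical end starts at a stop.
Contracting the floors gives a tree on $\{1,\dots,n\}$.

Let $B$ be one side of a stop of valence 2, with $F$ floors and charge $c$. It
has $\sum(rj_\Phi+1)-2F+1$ vertical ends and $\sum((r-2)j_\Phi+1)$ ends of each
other color. Therefore
\begin{equation} \label{eq-weight}
v(B)=(1-2c)\,e_r.
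\end{equation}
The same count for the whole curve shows that its charge is 1. By
\eqref{eq-weight} and the choice of the heights, our tree is a diagram. In
particular $d$ is of the form \eqref{eq-J}.

\smallskip
\textsl{Step 3: the sign.}
The $n-1$ vertical bounded edges have their columns and their reduced columns
in $(\ZZ e_r)^n/\ZZ e_r\subset K$. Since the diagram is a tree, the quotient of
$K$ by this sublattice is the direct sum of the lattices $K$ of the curves
$\pi(\Phi)$. The column of an edge of $\Phi$ maps to its column in
$\pi(\Phi)$. The same holds for the reduced column, because each vertical
branch at $\Phi$ has the label of a mark in dimension $r-1$. So we have
\begin{equation} \label{eq-block}
D=\pm D_{\mathrm{vert}}\prod_\Phi D(\pi(\Phi)),\qquad
\bar D=\pm\bar D_{\mathrm{vert}}\prod_\Phi\bar D(\pi(\Phi))
\end{equation}
with the same sign in both equations. Here $|D_{\mathrm{vert}}|$ is the product
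of the weights of the vertical bounded edges, and
$D_{\mathrm{vert}}/\bar D_{\mathrm{vert}}$ is the product of their ratios
$v/\bar v$. The two vertical branches at a stop have opposite vectors $v$, but
both have $\bar v=-e_r$. So a stop of valence 2 contributes a negative factor,
and a stop of valence 1 contributes the factor 1. Hence all $\pi(\Phi)$ are
odd, and
\[ \eps(C)=(-1)^J\prod_\Phi\eps(\pi(\Phi)). \]

\smallskip
\textsl{Step 4: gluing.}
Conversely, take a diagram. For each floor take an odd curve in $\RR^{r-1}$ of
the above degree through the projected points of the floor and its neighbors.
These data determine an unlabeled type, and hence all directions. Each floor
has a unique lift through its point, and this determines the lengths of the
vertical edges. There are finitely many such data, so for large enough gaps
these lengths are positive by \eqref{eq-weight} and definition
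\ref{def-diagram} (b). The curve is odd by \eqref{eq-weight} and the first
equation of \eqref{eq-block}, which holds for any curve glued in this way.

Since $\sum j_\Phi=J$, the formula follows. The sum is not empty: place $J$
floors with $j=0$ below one floor with $j=J$. So positivity follows by
induction on $r$.
\end{proof}

To compare these numbers with other invariants we solve the recursion. With the
convention $(-1)!!=1$ we set
\[ F_r(s):=\sum_{J\ge0}w^r_J\,\frac{s^{(r+1)J+1}}{((r+1)J+1)!},\qquad
   G_r(u):=\sum_{J\ge0}(-1)^J\,\frac{((2J-1)!!)^{r+1}\,u^{(r+1)J+1}}
   {((r+1)J+1)!}. \]

\begin{proposition} \label{prop-series}
For all $r\ge1$ we have $G_r(F_r(s))=s$.
\end{proposition}

\begin{proof}
For $r=1$ the two series are $\sinh$ and its inverse. Let $r\ge2$, and let $F$
and $G$ be obtained from $F_{r-1}$ and $G_{r-1}$ by multiplying the term of
index $j$ by $y^{-j}$. This is a rescaling of the variable, so $F$ and $G$ are
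inverse to each other by induction. We compute with formal power series over
$\QQ[y,y^{-1}]$.

Consider the trees that can hang from a given floor at height $t\in[0,s]$
through one of its edges. Their vertices have valences as in definition
\ref{def-diagram} and heights in $[0,s]$. A stop of valence 1 lies above its
neighbor. A stop of valence 2 lies between its neighbors, and the neighbor
farther from the given floor is the lower one if and only if the subtree beyond
the stop has positive charge. Give such a tree the weight
$y^{\text{charge}}\prod w^{r-1}_{j_\Phi}$, times the volume of its set of
allowed heights, divided by its number of automorphisms. Let $\phi(t)$ be the
sum of these weights; it is a power series in $s$ and $t$.

The corresponding sum for the trees that begin with a floor at height $t$ is
$\psi(t):=yF'(\phi(t))$. Let $\psi_+$ be its part with positive powers of $y$,
and $\psi_-:=\psi-\psi_+$. Integrating over the height of the first stop gives
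\begin{equation} \label{eq-phi}
\phi(t)=(s-t)+\int_0^t(t-t')\,\psi_+(t')\,dt'
 +\int_t^s(t'-t)\,\psi_-(t')\,dt'.
\end{equation}
The smallest vertex of a diagram is a floor, and all trees hanging from it have
charge at most 0. As the total charge is 1, this floor has $j=0$ and its only
hanging tree has charge 0. Each linear order of the other $n-1$ vertices has
volume $s^{n-1}/(n-1)!$. So by proposition \ref{prop-floor} the coefficient of
$y^0$ in $\phi(0)$ is $u:=F_r(s)$.

Set $\chi:=-\partial_t\phi$ and $z:=F(\phi)$. By \eqref{eq-phi} we have
$\partial_t^2\phi=yF'(\phi)$, so $\chi^2-2yz$ does not depend on $t$. The
series $\phi(0)$ and $\chi(0)$ have no positive powers of $y$, so the part of
$\chi^2-2yz$ with positive powers is $-2uy$. The series $\phi(s)$, $z(s)$ and
$\chi(s)-1$ have only positive powers of $y$, so the remaining part is $1$.
Hence
\[ \chi^2=1-2y(u-z). \]
Now set
\[ H(x):=\int_0^xG'(x')\,\big(1-2y(u-x')\big)^{-1/2}\,dx'. \]
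Then $\partial_tH(z)=\partial_t\phi/\chi=-1$, and so $s=H(z(0))-H(z(s))$.

We take the coefficient of $y^0$ in this equation. In $H(x)$ a power $y^{-j}$
occurs only together with powers of $x$ larger than $j$. So $H(z(s))$ has only
positive powers of $y$. Next, we have $z(0)=u+(\chi(0)^2-1)/2y$, and a
substitution gives
\[ H(z(0))-H(u)=\frac1y\int_1^{\chi(0)}
   G'\Big(u+\frac{\rho^2-1}{2y}\Big)\,d\rho, \]
where the integrand is expanded in $\rho-1$. This has only negative powers of
$y$. Therefore $s$ is the coefficient of $y^0$ in $H(u)$. Using
$(1-2x)^{-1/2}=\sum_j(2j-1)!!\,x^j/j!$ we get
\[ s=\sum_{j\ge0}(-1)^j((2j-1)!!)^{r+1}\int_0^u\frac{x^{rj}}{(rj)!}\,
   \frac{(u-x)^j}{j!}\,dx=G_r(u). \qedhere \]
\end{proof}

\begin{example}
The first values of $W^r_d$ with $d=(r-1)J+1$ are as follows.
\[ \begin{array}{c|rrrr}
 &J=0&J=1&J=2&J=3\\ \hline
r=2&1&1&8&240\\
r=3&1&-1&45&-14589\\
r=4&1&1&219&610863\\
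r=5&1&-1&987&-21390705
\end{array} \]
For instance, the 105 rational quintics through 10 points in $\RR^3$ split into
two invariant counts $75$ and $30$.
\end{example}

\section{Applications} \label{sec-app}

For $r=2$ the diagrams of definition \ref{def-diagram} are the marked floor
diagrams of genus 0 all of whose weights are odd. Their number is the
Welschinger invariant of the plane \cite{BM1,BM2}, which therefore equals
$W^2_d$.

Now let $r\ge3$ be odd. Solomon and Tukachinsky define invariants $\OGW_{d,n}$
of $(\CC\PP^r,\RR\PP^r)$ that count disks of degree $d$ with $n$ point-like
boundary conditions \cite{ST1}. For $r=3$ they recover Welschinger's invariants
\cite{W2}. For $r>3$ they include corrections from bounding chains. As in
\cite{ST2} corollary 1.9, we use the relative spin structure with
$\OGW_{1,2}=2$.

\begin{theorem} \label{thm-ogw}
Let $r\ge3$ be odd, and let $d,n\ge1$ satisfy $(r+1)(d-1)=(r-1)(n-2)$. If
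$d=(r-1)J+1$ then
\[ \OGW_{d,n}=2\,(-1)^{J(r+1)/2}\sum_C\eps(C), \]
where the sum is over the unlabeled rational tropical curves of degree $d$
through any $n$ general points of $\RR^r$. For all other $d$, both
$\OGW_{d,n}$ and the sum vanish.
\end{theorem}

\begin{proof}
Let $\bar\Omega$ be the enhanced superpotential of \cite{ST2}. We denote its
boundary variable by $s$, its Novikov variable by $q$ (so that a complex line
has weight $q^2$), and the variables for the powers of the normalized
Fubini-Study form by $t_0,\dots,t_r$. At $t=0$ set
\[ \lambda:=\partial_s\bar\Omega=\sum_{d,n}\OGW_{d,n}\,q^d\,
   \frac{s^{n-1}}{(n-1)!},\qquad
   \Omega_i:=\partial_{t_i}\bar\Omega. \]
We use the degree, unit and divisor axioms (\cite{ST2} proposition 4.19). They
say that these series lie in $\RR[q][[s]]$, that only pairs $(d,n)$ as in the
theorem occur in $\lambda$, that $\Omega_0=-s$, and that a further derivative
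$\partial_{t_1}$ acts on them as $\theta:=\frac12q\,\partial_q$. We also use
the second open WDVV equation of \cite{ST2} corollary 1.6. For the variables
$t_1$ and $t_i$ it reads
\begin{equation} \label{eq-wdvv}
\partial_s\Omega_{i+1}=\partial_s\lambda\cdot\theta\Omega_i-
  \theta\lambda\cdot\partial_s\Omega_i\qquad(0\le i\le r).
\end{equation}
Here $\Omega_{r+1}:=\kappa q^2\Omega_0$, where $h:=(r+1)/2$ and
$\kappa:=(-1)^h$ is the sign that the relative spin structure attaches to a
complex line.

The pairs that occur in $\lambda$ are $(d,n)=((h-1)k+1,\,hk+2)$ with $k\ge0$.
As $\lambda=2qs+\cdots$, we can solve for $s$ in the form
\[ s=\sum_{k\ge0}c_k\,q^{-k-1}\frac{\lambda^{hk+1}}{(hk+1)!},\qquad
   c_0=\frac12. \]
In the coordinates $(\lambda,q)$ equation \eqref{eq-wdvv} becomes
$\partial_\lambda\Omega_{i+1}=\theta\Omega_i$. For $i=r$ it says
$\theta\Omega_r=-\kappa q^2\partial_\lambda s$. The left hand side has no term
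with $q^0$, so $c_1=0$. Together the equations give $\theta^{r+1}s=\kappa
q^2\partial_\lambda^{r+1}s$, that is,
\[ c_{k+2}=\kappa\,\Big(\frac{k+1}2\Big)^{r+1}c_k. \]
So $c_k=0$ for odd $k$, and at $q=1$ we obtain
\[ s=\sum_{J\ge0}\kappa^J\,\frac{((2J-1)!!)^{r+1}\,(\lambda/2)^{(r+1)J+1}}
   {((r+1)J+1)!}. \]
By proposition \ref{prop-series}, the only non-zero invariants are thus
$\OGW_{d,n}=2(-\kappa)^Jw^r_J=2\kappa^JW^r_d$ for $(d,n)$ as in \eqref{eq-J}.
The claim now follows from theorem \ref{thm-main} and proposition
\ref{prop-floor}.
\end{proof}

\begin{remark}
The computation with \eqref{eq-wdvv} is a direct consequence of \cite{ST2} (see
\cite{A} for the formal structure of these equations), and we claim no novelty
for it. The point of theorem \ref{thm-ogw} is the tropical side. For even
$r\ge4$ we do not identify $W^r_d$ with a symplectic invariant.
\end{remark}

Our last application concerns real curves, for arbitrary colored degrees. A
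rational algebraic curve of degree $\Delta$ is a map from a punctured $\PP^1$
to the $r$-dimensional torus whose orders at the punctures are given by
$\Delta$. We use the correspondence theorem \cite{NS,T} in the following form.
Consider $n$ points of the torus over the complex Puiseux series whose
tropicalizations are general. Then each labeled tropical curve $C$ through the
tropical points has exactly $\mult C$ labeled algebraic lifts through the given
points.

\begin{corollary}
Let $r\ge2$, and let $\Delta$ be a colored degree satisfying \eqref{eq-dim}.
Through any $n$ points of the torus over the real Puiseux series with general
tropicalizations there pass at least $|W_\Delta|$ real rational curves of
degree $\Delta$. For odd $r$ and curves of degree $d$ this bound equals
$\frac12|\OGW_{d,n}|$.
\end{corollary}

\begin{proof}
By theorem \ref{thm-main} at least $|W_\Delta|$ odd unlabeled curves pass
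through the tropical points. Choose a labeling for each of them. Complex
conjugation acts on its lifts, and it fixes one since their number is odd. The
last statement is theorem \ref{thm-ogw}.
\end{proof}

\end{document}
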